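\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\def\HH{{\mathcal H}}
\def\II{{\mathcal I}}
\def\MM{{\mathcal M}}
\def\TT{{\mathcal T}}
\def\K{{\bf K}}
\def\bbC{\mathbb{C}}
\def\bbD{\mathbb{D}}
\def\bbT{\mathbb{T}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}

\title{The corona problem for de Branges--Rovnyak spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The corona theorem is known to hold for the multipliers of the de Branges--Rovnyak space $\HH(b)$ when $b$ is rational. We solve the corona problem for every $b$ in the unit ball of $H^\infty$, extreme or not. We give a pointwise necessary and sufficient condition for finitely many multipliers to generate the multiplier algebra, and thereby identify all its maximal ideals. The disc is dense in the maximal ideal space if and only if $b$ satisfies an explicit conformally invariant condition, which may fail for nonextreme $b$. The main tool is a sharpening of the Garnett--Jones theorem on Denjoy domains: corona solutions in $H^\infty$ can be chosen with imaginary parts dominated on the circle by those of the data.
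\end{abstract}

\maketitle

\section{Introduction}

Much of the operator theory on a Hilbert space of analytic functions is encoded in its multipliers. They form a commutative Banach algebra, and a basic problem is to find its maximal ideals. Equivalently, one has to decide for which multipliers $\varphi_1,\dots,\varphi_n$ the B\'ezout equation
\begin{equation}\label{eq:bezout}
\varphi_1\theta_1+\dots+\varphi_n\theta_n=1
\end{equation}
has a solution in multipliers $\theta_1,\dots,\theta_n$. For the Hardy space the answer is Carleson's corona theorem~\cite{C}: it is necessary and sufficient that $\sum|\varphi_j|$ be bounded below in the disc.

The de Branges--Rovnyak spaces $\HH(b)$, where $b$ is in the unit ball of $H^\infty$, originate in the model theory of contractions~\cite{BR}; the standard references are~\cite{Sa,FM}. If $b$ is an extreme point of the ball, $\HH(b)$ may be identified with the Sz.-Nagy--Foias model space of $b$. If $b$ is nonextreme, it is what remains of that space after a shift has been removed. This difference is at the basis of the paper~\cite{MT} of Mashreghi and Timotin, who determine the contractions modelled by the nonextreme spaces. Our starting point is the same pair of spaces, and the question of what the removed part does to the multipliers.

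The multipliers of $\HH(b)$ have been investigated by Lotto and Sarason~\cite{LS1,LS2}, by Su\'arez~\cite{Su}, and more recently by Malman and Seco~\cite{MS}. A corona theorem for rational $b$ has been proved by Fricain, Hartmann, Ross and Timotin~\cite{FHRT}. It extends work of Luo~\cite{L} on Dirichlet-type spaces, some of which are de Branges--Rovnyak spaces. To our knowledge the problem has remained open for general $b$. It is not a formal consequence of Carleson's theorem: for particular choices of $b$ it is the corona problem for Denjoy domains, which was solved by Garnett and Jones~\cite{GJ}.

We give here a complete solution. Let $a$ be the outer function with $|a|^2+|b|^2=1$ on the circle if $b$ is nonextreme, and $a=0$ if $b$ is extreme. It turns out that each multiplier $\varphi$ has a \emph{companion} $\psi\in H^\infty$, such that $\overline{\psi(1/\bar z)}$ is an approximate continuation of $\varphi$ to the exterior of the disc. Theorem~\ref{th:main} says that \eqref{eq:bezout} is solvable if and only if
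\[
\inf_{\bbD}\sum_j|\varphi_j|>0\qquad\text{and}\qquad
\inf_{\bbD}\Big(\sum_j|\psi_j|+\frac{|a|}{\sqrt{1-|b|^2}}\Big)>0,
\]
and the solutions satisfy estimates that do not depend on $b$. So the maximal ideals come from the disc, and from the part of its exterior that is the reflection of the region where $|a|^2$ is negligible with respect to $1-|b|^2$.

We then determine in Theorem~\ref{th:dense} when the disc alone is dense. Compose $b$ on both sides with automorphisms of the disc so as to obtain functions $\beta$ with $\beta(0)=0$. The condition is that, along any sequence of such functions,
\[
\int_\bbT\log(1-|\beta|^2)\,dm\to-\infty\quad\Longrightarrow\quad\int_\bbT(1-|\beta|^2)\,dm\to0.
\]
In other words, wherever $b$ looks extreme it has to look inner. This is true if $\log(1-|b|^2)\in BMO$, which covers the case of~\cite{FHRT}, and for all nonextreme $b$ with $|b|^2\in C^2(\bbT)$. It is false for some very simple nonextreme functions.

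The proofs depend on a result about $H^\infty$ itself, Theorem~\ref{th:real}: corona data $f_j$ always admit solutions $g_j$ with $|\Im g_j|\le C\max_i|\Im f_i|$ almost everywhere on the circle. For data that are real on an open subset of the circle this is the theorem of Garnett and Jones. We borrow from their work the reduction to real data, and the idea that the difficulty is confined to the region where a certain set has large harmonic measure. Their constructions are replaced by a duality argument, with Carleson's theorem as the only deep input.

The paper is organized as follows. Section~2 contains preliminaries. Companions are introduced in Section~3, and the necessity of the two conditions above is proved in Section~4. Sufficiency occupies the next three sections: an estimate for $H^1$ functions, obtained in Section~5, is applied in Section~6 to the B\'ezout equation in $H^\infty$ and in Section~7 to a construction needed for nonextreme $b$. Section~8 contains the main result, and Section~9 deals with the density of the disc.

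\section{Preliminaries}

\subsection{General notations}

We write $m$ for normalized Lebesgue measure on the unit circle $\bbT$, $\zeta$ for the variable on $\bbT$, and $P[g]$ for the Poisson integral of $g$. Integrals are taken with respect to $m$, and relations on $\bbT$ hold almost everywhere. For a measurable set $E\subset\bbT$ and $0<c<1$ put
\[
\omega(z,E)=P[1_E](z),\qquad \Lambda(E,c)=\{z\in\bbD:\omega(z,E)\ge c\}.
\]
$H^p_0$ consists of the functions in $H^p$ that vanish at $0$. We use freely the basic theory of Hardy spaces~\cite{G}, in particular the fact that a function in the Smirnov class with boundary values in $L^p$ belongs to $H^p$. Two further results are needed.

\emph{Carleson's theorem}~\cite{C,G}. If $f_j\in H^\infty$ and $\delta^2\le\sum_{j=1}^n|f_j|^2\le1$ in $\bbD$, then $\sum f_jg_j=1$ for some $g_j\in H^\infty$ with $\|g_j\|_\infty\le C(n,\delta)$.

\emph{The Toeplitz corona theorem}~\cite[Chapter 8]{AM}. If $f_1,f_2\in H^\infty$ and the kernel $(f_1(z)\overline{f_1(w)}+f_2(z)\overline{f_2(w)}-1)/(1-z\bar w)$ is positive semidefinite, then $f_1g_1+f_2g_2=1$ for some $g_1,g_2\in H^\infty$ with $|g_1|^2+|g_2|^2\le1$.

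\subsection{de Branges--Rovnyak spaces and the Sz.-Nagy--Foias model}

Throughout, $b:\bbD\to\bbD$ is analytic and $\Delta=(1-|b|^2)^{1/2}$ on $\bbT$. The function $b$ is nonextreme if and only if $\log\Delta\in L^1$. In this case $a$ is an outer function with $|a|=\Delta$; otherwise $a=0$. The space $\HH(b)$, with norm $\|\cdot\|_b$, has reproducing kernel
\[
k_w(z)=\frac{1-b(z)\overline{b(w)}}{1-z\bar w}.
\]
Equivalently, it is the range of $(I-T_bT_b^*)^{1/2}$ with the range norm, $T_b$ being multiplication by $b$ on $H^2$. It is contained contractively in $H^2$, and also in $\HH(sb)$ whenever $\|s\|_\infty\le1$. Its multiplier algebra is denoted by $\MM_b$, and the multiplier norm by $\|\cdot\|_\MM$. We have $\MM_b\subset H^\infty$ and $\|\varphi\|_\infty\le\|\varphi\|_\MM$.

If $b$ is nonextreme, then $b\in\HH(b)$, the polynomials are dense in $\HH(b)$, and multiplication by $z$ is a bounded operator $Y$ on $\HH(b)$ with
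\begin{equation}\label{eq:Y}
Y^*f=S^*f+\langle f,b\rangle_b\,S^*b,
\end{equation}
where $S^*f=(f-f(0))/z$. See~\cite[II-9 and Chapter IV]{Sa}.

The Sz.-Nagy--Foias model space of $b$~\cite{SF} is
\[
\begin{split}
\K_b&=(H^2\oplus\overline{\Delta L^2})\ominus\{bh\oplus\Delta h:h\in H^2\}\\
&=\{f\oplus u\in H^2\oplus\overline{\Delta L^2}:\ \bar bf+\Delta u\in\overline{H^2_0}\},
\end{split}
\]
where $\overline{\Delta L^2}$ is a closure, while $\overline{H^2_0}$ is the space of conjugate functions. For $x=f\oplus u\in\K_b$ we define two functions in $H^2$,
\[
\pi x=f,\qquad \pi_*x=\bar\zeta(b\bar f+\Delta\bar u).
\]
The next lemma collects the properties of these maps that we need; they are essentially known.

\begin{lemma}\label{le:model}
\begin{enumerate}
\item Both $\pi$ and $\pi_*$ map $\K_b$ onto $\HH(b)$, and
\[
\|f\|_b=\min\{\|x\|:\pi x=f\}=\min\{\|x\|:\pi_*x=f\}.
\]
\item If $\pi x=0$, then $\pi_*x=ah$ with $h\in H^2$, $\|h\|_2\le\|x\|$. Moreover, $\|ah\|_b\le\|h\|_2$ for all $h\in H^2$.
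\item If $f_1,\dots,f_k\in\HH(b)$ and $f$ is outer with $|f|^2=\sum|f_i|^2$ on $\bbT$, then $f\in\HH(b)$ and $\|f\|_b^2\le\sum\|f_i\|_b^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The statement about $\pi$ follows from $\pi\pi^*=I-T_bT_b^*$, where $\pi$ is viewed as an operator into $H^2$. A direct computation shows that
\[
f\oplus u\mapsto\bar\zeta(b\bar f+\Delta\bar u)\oplus\bar\zeta(\Delta\bar f-\bar b\bar u)
\]
is an isometric antilinear involution of $\K_b$, which interchanges $\pi$ and $\pi_*$.

(2) If $x=0\oplus u$, then $\pi_*x=\bar\zeta\Delta\bar u\in H^2$. For extreme $b$ the logarithm of its modulus is not integrable, so it vanishes. For nonextreme $b$ the function $h=\pi_*x/a$ is in the Smirnov class and $|h|=|u|$. Conversely, for nonextreme $b$ and $h\in H^2$, the vector $x=0\oplus\overline{\zeta ah}/\Delta$ is in $\K_b$, and $\pi_*x=ah$.

(3) Choose $f_i\oplus u_i\in\K_b$ of norm $\|f_i\|_b$. The functions $\phi_i=f_i/f$ are in $H^\infty$, with $\sum|\phi_i|^2=1$ and $\sum\bar\phi_if_i=f$ on $\bbT$. If $u=\sum\bar\phi_iu_i$, then $|u|^2\le\sum|u_i|^2$ and $\bar bf+\Delta u=\sum\bar\phi_i(\bar bf_i+\Delta u_i)\in\overline{H^2_0}$.
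\end{proof}

\subsection{Two means}

For $z\in\bbD$ let $b_z=(b-b(z))/(1-\overline{b(z)}b)$. On $\bbT$ we put
\begin{equation}\label{eq:rho}
\rho_z=1-|b_z|^2=\frac{(1-|b(z)|^2)\Delta^2}{|1-\overline{b(z)}b|^2}\le\frac{4\Delta^2}{1-|b(z)|^2}.
\end{equation}
The arithmetic and the geometric mean of $\rho_z$ with respect to harmonic measure at $z$ are
\[
A_b(z)=P[\rho_z](z),\qquad G_b(z)=\exp P[\log\rho_z](z)=\frac{|a(z)|^2}{1-|b(z)|^2}.
\]
Thus $0\le G_b\le A_b\le1$. We have $G_b\equiv0$ if and only if $b$ is extreme, and $A_b\equiv0$ if and only if $b$ is inner.

\section{Multipliers and their companions}

Let $\II_b$ be the space of measurable functions $g$ on $\bbT$ that vanish where $\Delta=0$ and satisfy
\[
\|g\|_\II:=\sup\{\|gf/\Delta\|_2:\|f\|_b\le1\}<\infty,
\]
with the convention $0/0=0$. If $g\in\II_b$ and $|g'|\le|g|$, then $g'\in\II_b$ and $\|g'\|_\II\le\|g\|_\II$. Also, $\Delta\in\II_b$.

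\begin{lemma}\label{le:I}
Let $z\in\bbD$.
\begin{enumerate}
\item If $g\in\II_b$, then $P[|g|](z)\le\|g\|_\II A_b(z)^{1/2}$. In particular, $\|g\|_\infty\le\|g\|_\II$.
\item If $g\in\II_b\cap H^\infty$, then $|g(z)|\le\|g\|_\II G_b(z)^{1/2}$.
\item $\|\rho_z^{1/2}\|_\II\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Testing on $f=k_z$ gives $P[|g|^2/\rho_z](z)\le\|g\|_\II^2$. Then (1) follows from the Cauchy--Schwarz inequality, and (2) from Jensen's inequality. For (3), a comparison of kernels shows that multiplication by $(1-|b(z)|^2)^{1/2}/(1-\overline{b(z)}b)$, the Crofoot transform, maps $\HH(b)$ isometrically onto $\HH(b_z)$, and hence contractively into $H^2$.
\end{proof}

We call $\psi\in H^\infty$ a \emph{companion} of $\varphi\in H^\infty$ if $\varphi-\bar\psi\in\II_b$. The relation is symmetric, and it is preserved by sums and products. The next proposition says that multipliers lift from $\HH(b)$ to $\K_b$. For extreme $b$ the companion is unique, and it is given by the conjugation on $\MM_b$ found by Lotto and Sarason~\cite{LS1}. For nonextreme $b$ the proposition may be seen as a Nehari-type counterpart of their description of multipliers by means of Hankel operators~\cite{LS2}.

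\begin{proposition}\label{pr:companion}
\begin{enumerate}
\item If $\psi$ is a companion of $\varphi$, then for each $x\in\K_b$ there is $x'\in\K_b$ with
\[
\pi x'=\varphi\,\pi x,\qquad\pi_*x'=\psi\,\pi_*x,\qquad\|x'\|\le(\|\varphi\|_\infty+\|\varphi-\bar\psi\|_\II)\|x\|.
\]
In particular, $\varphi\in\MM_b$ and $\|\varphi\|_\MM\le\|\varphi\|_\infty+\|\varphi-\bar\psi\|_\II$.
\item Every $\varphi\in\MM_b$ has a companion $\psi$ with $\|\varphi-\bar\psi\|_\II\le2\|\varphi\|_\MM$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $x=f\oplus u$ and $f^-=\bar bf+\Delta u$, so that $|f^-|=|\pi_*x|$. Define $x'=\varphi f\oplus u'$, where $u'=\varphi u-(\varphi-\bar\psi)f^-/\Delta$. Then $\bar b\varphi f+\Delta u'=\bar\psi f^-\in\overline{H^2_0}$, and the assertions follow from Lemma~\ref{le:model}(1).

(2) Suppose $\|\varphi\|_\MM=1$. Given $F\in\HH(b)$, choose $x=f\oplus u$ with $\pi_*x=F$ and $\|x\|=\|F\|_b$, and then $x'=\varphi f\oplus u'\in\K_b$ with $\|x'\|\le\|x\|$. Setting $F^\sharp=\pi_*x'$ and $v=\bar\zeta(\overline{\varphi u}-\overline{u'})$, we obtain
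\begin{equation}\label{eq:split}
\bar\varphi F=F^\sharp+\Delta v,\qquad F^\sharp\in\HH(b),\quad\|v\|_2\le2\|F\|_b.
\end{equation}

Assume first that $b$ is extreme, and fix $F_0\neq0$ in $\HH(b)$, with corresponding $F_0^\sharp,v_0$. The $H^1$ function $F_0F^\sharp-FF_0^\sharp=\Delta(Fv_0-F_0v)$ vanishes, because $\log\Delta\notin L^1$. Hence $F^\sharp=\psi F$ for all $F$, where $\psi=F_0^\sharp/F_0$. The functions in $\HH(b)$ have no common zero, so $\psi$ is analytic. Being a multiplier, it is bounded, and \eqref{eq:split} gives $\|\bar\varphi-\psi\|_\II\le2$.

Assume now that $b$ is nonextreme. For $h\in L^1$ define
\[
p(h)=\inf_F\|F\|_b\|\Delta h/F\|_2=\tfrac12\inf_F\big(\|F\|_b^2+\|\Delta h/F\|_2^2\big),
\]
the infima being taken over outer functions $F\in\HH(b)$. By Lemma~\ref{le:model}(3) and the inequality
\[
\frac{|h_1+h_2|^2}{|F_1|^2+|F_2|^2}\le\frac{|h_1|^2}{|F_1|^2}+\frac{|h_2|^2}{|F_2|^2},
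\]
$p$ is a seminorm. Taking $F=aO$, with $O$ outer and $|O|^2=|h|+\epsilon$, we see that $p(h)\le\|h\|_1$.

Let $h\in H^1_0$, and let $F$ be outer with $\Delta h/F\in L^2$. By \eqref{eq:split}, $\bar\varphi h=F^\sharp h/F+v\Delta h/F$. Therefore $F^\sharp h/F$ is integrable, and so it belongs to $H^1_0$. It follows that $|\int\bar\varphi h|\le2p(h)$ on $H^1_0$. The Hahn--Banach theorem yields $g\in L^\infty$ such that $\psi:=\bar\varphi-g\in H^\infty$ and $|\int gh|\le2p(h)$ for all $h\in L^1$. Taking $h=Fk/\Delta$, with $k$ bounded and supported where $\Delta$ is bounded below, we get $\|gF/\Delta\|_2\le2\|F\|_b$ for outer $F$. By Lemma~\ref{le:model}(3) this extends to all $F\in\HH(b)$.
\end{proof}

Two consequences will be used repeatedly: a companion of a multiplier is a multiplier, and any $\varphi\in H^\infty$ with $\Im\varphi\in\II_b$ is a multiplier.

\begin{example}\label{ex:denjoy}
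Let $K\subsetneq\bbT$ be compact, and let $b$ be outer, with $|b|=1/2$ on $K$ and $|b|=1$ elsewhere on $\bbT$. Then $b$ is extreme and $\II_b=1_KL^\infty$. So $\psi$ is a companion of $\varphi$ precisely when $\overline{\psi(1/\bar z)}$ continues $\varphi$ analytically across $\bbT\setminus K$. Thus $\MM_b$ is the algebra of bounded analytic functions on the Denjoy domain $\widehat\bbC\setminus K$.
\end{example}

\section{Some necessary conditions}

Let $\varphi_1,\dots,\varphi_n\in\MM_b$, and let $\psi_1,\dots,\psi_n$ be any companions of them. We consider the conditions
\smallskip

({\bf C1}) $\inf_{z\in\bbD}\sum_j|\varphi_j(z)|>0$,
\smallskip

({\bf C2}) $\inf_{z\in\bbD}\big(\sum_j|\psi_j(z)|+G_b(z)^{1/2}\big)>0$.

\begin{lemma}\label{le:necessary}
If $\sum\varphi_j\HH(b)=\HH(b)$, then {\rm(C1)} and {\rm(C2)} hold.
\end{lemma}

\begin{proof}
By the open mapping theorem, each $f\in\HH(b)$ can be written as $\sum\varphi_jf_j$ with $\|f_j\|_b\le C\|f\|_b$. Taking $f=k_z$ and evaluating at $z$ gives (C1).

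Next, choose $x\in\K_b$ with $\pi_*x=k_z$ and $\|x\|=\|k_z\|_b$. Write $\pi x=\sum\varphi_j\pi x_j$ with $\|x_j\|\le C\|x\|$, and let $x_j'$ be given by Proposition~\ref{pr:companion}(1). Since $\pi(x-\sum x'_j)=0$, Lemma~\ref{le:model}(2) shows that
\[
k_z=\sum\psi_j\,\pi_*x_j+ah,\qquad\|h\|_2\le C'\|k_z\|_b,
\]
with $C'$ independent of $z$. Evaluating at $z$ and dividing by $\|k_z\|_b^2$, we obtain $1\le C\sum|\psi_j(z)|+C'G_b(z)^{1/2}$.
\end{proof}

In general (C1) does not imply (C2). The following lemma provides the examples.

\begin{lemma}\label{le:bad}
Suppose $g\in\II_b$, $0\le g\le1$, and the points $w_n\in\bbD$ satisfy $P[g](w_n)\ge c>0$ and $G_b(w_n)\to0$. Then there is a noninvertible $\varphi\in\MM_b$ with $\inf_\bbD|\varphi|>0$.
\end{lemma}

\begin{proof}
Let $W$ be analytic in $\bbD$ with $\Im W=P[g]$, and put $\lambda_n=W(w_n)$; thus $c\le\Im\lambda_n\le1$. After passing to a subsequence, either $\lambda_n\to\lambda\in\bbC$, or $\Re\lambda_n\to\pm\infty$ and $|\Re(\lambda_n-\lambda_k)|\ge1$ for $n\ne k$. Define accordingly
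\[
\Theta(w)=\tanh\frac{w-\bar\lambda}4\qquad\text{or}\qquad\Theta(w)=\prod_n\Big(\mp\tanh\frac{w-\bar\lambda_n}4\Big).
\]
The formula $|\tanh(x+iy)|^2=(\cosh2x-\cos2y)/(\cosh2x+\cos2y)$ shows that $\Theta$ is bounded by $1$ in the strip $|\Im w|<2$, and bounded away from $0$ for $0\le\Im w\le1$. Also, $\Theta(\bar\lambda_n)\to0$.

The functions $\varphi=\Theta(W)$ and $\psi=\overline{\Theta(\overline W)}$ belong to $H^\infty$. Since $|\Theta'|\le1$ for $|\Im w|\le1$, we have $|\varphi-\bar\psi|\le2g$ on $\bbT$. So $\varphi$ is a multiplier with companion $\psi$. It satisfies (C1), but not (C2), because $\psi(w_n)\to0$.
\end{proof}

\begin{example}\label{ex:bad}
If $b$ is extreme and not inner, the lemma applies with $g=\Delta$ and $w_n=0$. For a nonextreme example, take any $b$ with
\[
\Delta(e^{it})^2=\tfrac12\quad(0<t<\pi),\qquad\Delta(e^{it})^2=\exp(-|t|^{-1/2})\quad(-\pi<t<0).
\]
Let $g$ be the characteristic function of the upper semicircle; it is in $\II_b$, since $g\le\sqrt2\Delta$. For $0<r<1$ we have $P[g](r)=1/2$ and $1-|b(r)|^2\ge P[\Delta^2](r)\ge1/4$, while $a(r)\to0$ as $r\to1$. So the lemma applies again, and the corona theorem in its usual form fails.
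\end{example}

\section{An estimate for functions in $H^1$}

The $H^1$ norm of a function is not controlled by the $L^1$ norm of its real part. We show in this section that, if the function is also controlled on a set $E$, then it is controlled near $E$, up to a factor that is harmless on $\Lambda(E,c)$.

We begin with a variant of Hall's lemma. For $z,w\in\bbD$ let
\[
\varrho(z,w)=\Big|\frac{z-w}{1-\bar wz}\Big|,\quad D_z=\{w:\varrho(z,w)\le\tfrac12\},\quad I_z=\{\zeta\in\bbT:|\zeta-z|<2(1-|z|)\}.
\]

\begin{lemma}\label{le:hall}
Let $S\ge0$ be superharmonic in $\bbD$. The union of the arcs $I_z$ for which $S\ge1$ on $D_z$ has measure at most $CS(0)$, where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Assume $S(0)<\infty$, and write $S=P[\sigma]+\int\log(1/\varrho(\cdot,w))\,d\mu(w)$. If $S\ge1$ on $D_z$, averaging over $\partial D_z$ with respect to harmonic measure at $z$ gives
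\[
1\le P[\sigma](z)+\int\min\Big(\log2,\log\frac1{\varrho(z,w)}\Big)\,d\mu(w).
\]
With $w^*=w/|w|$ we have $|w^*-z|\le2|1-\bar wz|$, so the integrand is at most
\[
1-\varrho(z,w)^2=\frac{(1-|z|^2)(1-|w|^2)}{|1-\bar wz|^2}\le8\,\frac{1-|z|^2}{|w^*-z|^2}\log\frac1{|w|}.
\]
Hence $P[\nu](z)\ge1/8$, where $\nu$ is the sum of $\sigma$ and the radial projection of $\log(1/|w|)\,d\mu(w)$. As $\|\nu\|=S(0)$, the weak type inequality for the nontangential maximal function ends the proof.
\end{proof}

\begin{proposition}\label{pr:H1}
For each $0<c<1$ there is a constant $C_0=C_0(c)$ with the following property. Given a measurable set $E\subset\bbT$, let $\TT(E,c)$ be the set of measurable functions $\tau:\bbT\to[0,1]$ such that $P[\log(1/\tau)]\le C_0$ on $\Lambda(E,c)$. Then for every $F\in H^1$ there is $\tau\in\TT(E,c)$ with
\[
\int_\bbT\tau|F|\le C_0\,Q_E(F),\qquad\text{where}\quad Q_E(F)=\int_E|F|+\int_\bbT|\Re F|.
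\]
\end{proposition}

\begin{proof}
We may suppose that $F\ne0$ and that $\Lambda=\Lambda(E,c)$ is not empty.

\emph{Step 1.} For $w\in\bbC$ put $w_+=|\Re w|+i\Im w$, and define
\[
B(w)=\log|1+w_+|,\qquad V(w)=\Re\frac1{1+w_+},\qquad U=B+V.
\]
These functions are Lipschitz, harmonic off the imaginary axis, and symmetric with respect to it. At the point $iy$, the right derivatives of $B$ and $U$ in the real direction are $1/(1+y^2)$ and $2y^2/(1+y^2)^2$. They are nonnegative, so $B$ and $U$ are subharmonic in $\bbC$. We also have
\begin{equation}\label{eq:BV}
\begin{gathered}
\log^+|w|\le B(w)\le\log(1+|w|),\\
0<V(w)\le\min(1,1/|w|),\qquad V(w)\ge\tfrac12\ \text{ for }|w|\le1.
\end{gathered}
\end{equation}
Finally, $U(w/t)-1$ is the derivative with respect to $t$ of $\Re\big(t\log(1+w_+/t)\big)$. Therefore
\begin{equation}\label{eq:scale}
\int_0^\infty(U(w/t)-1)\,dt=|\Re w|,
\end{equation}
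and the integral of the modulus of the integrand is $O(|w|)$.

\emph{Step 2.} Since $F\in H^1$, the subharmonic functions $B(F/t)$ and $U(F/t)$ are majorized by the Poisson integrals of their boundary values. So, for $t>0$,
\[
S_t=P[U(F/t)]-U(F/t)+\omega\big(\cdot,E\cap\{|F|>t\}\big)
\]
is a nonnegative superharmonic function. By \eqref{eq:scale} and Fubini's theorem,
\begin{equation}\label{eq:St}
\int_0^\infty S_t(0)\,dt=\int_\bbT|\Re F|-|\Re F(0)|+\int_E|F|\le Q_E(F).
\end{equation}
Let $L_t=P[\log^+(|F|/t)]$ and $\kappa=2+\log(1+12/c)$. We claim that
\begin{equation}\label{eq:claim}
\omega(z,E)\ge c/3\ \text{ and }\ L_t(z)\ge\kappa\quad\Longrightarrow\quad S_t(z)\ge c/12.
\end{equation}
Indeed, if $|F(z)|\ge12t/c$, we drop the nonnegative contribution of $B$ and use \eqref{eq:BV}:
\[
S_t(z)\ge P[V(F/t)](z)-\frac c{12}+\omega\big(z,E\cap\{|F|>t\}\big)\ge\frac12\omega(z,E)-\frac c{12}\ge\frac c{12}.
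\]
If $|F(z)|<12t/c$, then \eqref{eq:BV} gives $S_t(z)\ge L_t(z)-\log(1+12/c)-1\ge1$.

\emph{Step 3.} As $t$ increases, $L_t(z)$ decreases continuously from $\infty$ to $0$. Let $\lambda(z)$ be the value of $t$ for which $L_t(z)=3\kappa$. If $z\in\Lambda$ and $t<\lambda(z)$, then Harnack's inequality and \eqref{eq:claim} show that $S_t\ge c/12$ on $D_z$. Define
\[
N(\zeta)=\sup\{\lambda(z):z\in\Lambda,\ \zeta\in I_z\},\qquad\sup\emptyset=0.
\]
Lemma~\ref{le:hall} gives $m(\{N>t\})\le12CS_t(0)/c$, so $\|N\|_1\le12CQ_E(F)/c$ by \eqref{eq:St}.

Let $H$ be the square of the Hardy--Littlewood maximal function of $N^{1/2}$. Then $\|H\|_1\le C'\|N\|_1$. For $z\in\Lambda$ we have $N\ge\lambda(z)$ on $I_z$, whence
\[
H(\zeta)\ge c_0\lambda(z)\frac{(1-|z|)^2}{|\zeta-z|^2}\qquad(\zeta\in\bbT),
\]
with an absolute constant $c_0\in(0,1)$. Put $\tau=\min(1,H/|F|)$. Then $\int\tau|F|\le\|H\|_1$ and, for $z\in\Lambda$,
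\[
\log\frac1{\tau(\zeta)}\le\log^+\frac{|F(\zeta)|}{\lambda(z)}+\log\frac1{c_0}+2\log\frac{|\zeta-z|}{1-|z|}.
\]
The Poisson integral at $z$ of the right hand side is $3\kappa+\log(1/c_0)+2\log(1+|z|)$, which is bounded in terms of $c$.
\end{proof}

\section{Almost real solutions of the B\'ezout equation}

The first application of Proposition~\ref{pr:H1} produces meromorphic functions that have prescribed principal parts and are real outside $E$.

\begin{lemma}\label{le:principal}
Let $q,g$ be in the unit ball of $H^\infty$, and suppose $|q|\ge\eta>0$ on $\bbD\setminus\Lambda(E,c)$. Then there is $k\in H^\infty$, with $\|k\|_\infty\le C(c,\eta)$, such that $k+g/q$ is real on $\bbT\setminus E$.
\end{lemma}

\begin{proof}
If $m(E)=0$, take $k=-g/q$. Otherwise $\Lambda(E,c)$ is not empty. Note that $|q|\ge\eta$ on $E'=\bbT\setminus E$, since $\omega(\cdot,E)$ has radial limit $0$ almost everywhere on $E'$.

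Let $F\in H^1_0$. Take $\tau$ from Proposition~\ref{pr:H1}, and let $T$ be outer with $|T|=\tau$. Then $|T|\ge e^{-C_0}$ on $\Lambda(E,c)$. By Carleson's theorem, $q\xi_1+T\xi_2=1$, where the norms of $\xi_1,\xi_2\in H^\infty$ are bounded in terms of $c$ and $\eta$. Since $\int_\bbT g\xi_1F=0$,
\[
\int_{E'}\frac{gF}q=-\int_Eg\xi_1F+\int_{E'}\frac{g\xi_2TF}q.
\]
Consequently there is $R=R(c,\eta)$ such that
\begin{equation}\label{eq:dual}
\Big|\int_{E'}\frac{gF}q\Big|\le R\Big(\int_E|F|+\int_{E'}|\Re F|\Big)\qquad(F\in H^1_0).
\end{equation}

Consider the set of $k\in L^\infty$ such that $|k|\le R$ on $E$, while $k+g/q$ takes values in $[-R,R]$ on $E'$. It is convex and weak* compact. If it did not meet $H^\infty$, there would be $F\in H^1_0$ with $\Re\int kF>0$ for all $k$ in the set. But the minimum of $\Re\int kF$ over the set is
\[
-\Re\int_{E'}\frac{gF}q-R\int_E|F|-R\int_{E'}|\Re F|,
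\]
which is not positive by \eqref{eq:dual}.
\end{proof}

\begin{theorem}\label{th:real}
Suppose $f_1,\dots,f_n\in H^\infty$ and $0<\delta^2\le\sum|f_j|^2\le1$ in $\bbD$. Then there are $g_1,\dots,g_n\in H^\infty$ with $\sum f_jg_j=1$, $\|g_j\|_\infty\le C(n,\delta)$, and
\[
|\Im g_j|\le C(n,\delta)\max_i|\Im f_i|\qquad\text{a.e. on }\bbT.
\]
\end{theorem}

\begin{proof}
Put $\gamma=(\sum(\Im f_j)^2)^{1/2}$, $E=\{\zeta\in\bbT:\gamma(\zeta)>\delta/4\}$ and $q=\sum f_j^2$. In the disc we have $\gamma\le P[\gamma]\le\delta/4+\omega(\cdot,E)$. So, outside $\Lambda(E,\delta/4)$,
\[
|q|\ge\Re q=\sum|f_j|^2-2\gamma^2\ge\delta^2/2.
\]
Carleson's theorem gives $h_j$ with $\sum f_jh_j=1$. By Lemma~\ref{le:principal} there are $k_j\in H^\infty$ such that $r_j=k_j+h_j/q$ is real on $\bbT\setminus E$. The norms of $h_j$ and $k_j$ are bounded in terms of $n$ and $\delta$. Define
\[
g_j=h_j+qk_j-f_j\sum_if_ik_i.
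\]
Then $\sum f_jg_j=1$. On $E$ the estimate for $\Im g_j$ follows from the bound on $\|g_j\|_\infty$. On $\bbT\setminus E$ we have
\[
g_j=qr_j+f_j\Big(\frac1q-\sum_if_ir_i\Big).
\]
Here the $r_i$ are real and bounded, $|q|\ge\delta^2/2$, $|\Im f_i|\le\gamma$ and $|\Im q|\le2\gamma$. Hence $|\Im g_j|\le C(n,\delta)\gamma$.
\end{proof}

\section{Construction of certain companions of zero}

In this section $b$ is nonextreme. The companions of $0$ are the functions in $H^\infty\cap\II_b$, and Lemma~\ref{le:I}(2) bounds them by multiples of $G_b^{1/2}$. In order to exploit (C2) we need a single such function that attains this bound on a whole region.

\begin{proposition}\label{pr:zero}
Suppose $b$ is nonextreme, $K\ge1$, $0<c<1$, and $1_E\in\II_b$ with $\|1_E\|_\II\le K$. Then there is $\psi_0\in H^\infty\cap\II_b$ such that $\|\psi_0\|_\II\le C(K,c)$ and $|\psi_0|^2\ge G_b$ on $\Lambda(E,c)$.
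\end{proposition}

The proof uses two lemmas. The first one replaces $b$ by a function whose values on $E$ lie in a Stolz angle.

\begin{lemma}\label{le:stolz}
Under the hypotheses of the proposition, there is $s$ in the unit ball of $H^\infty$ such that $\beta=sb$ satisfies
\[
|1-\beta|\le8K^2(1-|\beta|)\ \text{ on }E,\qquad|1-\beta|\le8K^2c^{-3}(1-|b|^2)\ \text{ on }\Lambda(E,c).
\]
\end{lemma}

\begin{proof}
The weight $v=\frac12(1+K^{-2}\Delta^{-2}1_E)$ satisfies $\int|f|^2v\le\|f\|_b^2$ for $f\in\HH(b)$. It is integrable, as $1\in\HH(b)$. Let $\chi\in H^\infty$ be outer with $|\chi|^2=1/v$. Then $f\mapsto f/\chi$ is a contraction from $\HH(b)$ to $H^2$, which means that the kernel $\chi(z)\overline{\chi(w)}/(1-z\bar w)-k_w(z)$ is positive semidefinite. By the Toeplitz corona theorem, $\alpha\chi+sb=1$ with $\alpha,s\in H^\infty$ and $|\alpha|^2+|s|^2\le1$. On $E$ we obtain
\[
|1-\beta|^2=|\alpha\chi|^2\le2K^2\Delta^2(1-|\beta|^2)\le4K^2\Delta^2|1-\beta|.
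\]
So $|1-\beta|\le4K^2\Delta^2$ on $E$, and the first inequality follows from $\Delta^2\le2(1-|\beta|)$.

The function $h=(1-\beta)^{-1/2}$ satisfies $|h|\le\sqrt2\Re h$, so $P[|h|]\le\sqrt2|h|$ in $\bbD$. Since $1_E\le(4K^2\Delta^2|h|^2)^{1/3}$, H\"older's inequality gives, for $z\in\Lambda(E,c)$,
\[
c^3\le4K^2P[\Delta^2](z)\,\big(P[|h|](z)\big)^2\le8K^2\frac{1-|b(z)|^2}{|1-\beta(z)|}.\qedhere
\]
\end{proof}

\begin{lemma}\label{le:onef}
Suppose $\gamma\in H^\infty$, $\|\gamma\|_\infty<1$, and $|1-\gamma|\le L(1-|\gamma|)$ on $E$. For each $f$ in the unit ball of $\HH(\gamma)$ there is $\tau\in\TT(E,c)$ with $\int\tau|f|^2/|1-\gamma|\le C(L,c)$.
\end{lemma}

\begin{proof}
Choose $x=f\oplus u\in\K_\gamma$ with $\|x\|\le1$, and let $\Delta_\gamma=(1-|\gamma|^2)^{1/2}$. The function
\[
F=\frac{\zeta f\,\pi_*x}{1-\gamma}=\frac{|f|^2}{1-\gamma}-|f|^2+\frac{\Delta_\gamma f\bar u}{1-\gamma}
\]
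belongs to $H^1_0$. Put $v=\Delta_\gamma^2/|1-\gamma|^2$ and $X^2=\int|f|^2v<\infty$, and note that $\Re\frac1{1-\gamma}=\frac{1+v}2$. From $\Re\int F=0$ we get $X^2\le1+2X$, so $X<3$. Therefore
\[
\Big\|F-\frac{|f|^2}{1-\gamma}\Big\|_1\le1+X\le4.
\]
It follows that $\|\Re F\|_1\le9$. Since $1/|1-\gamma|\le Lv$ on $E$, we also have $\int_E|F|\le9L+4$. Proposition~\ref{pr:H1} gives $\tau\in\TT(E,c)$ with $\int\tau|F|\le C_0(9L+13)$, and we conclude by using once more the last displayed inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:zero}]
We may suppose $\Lambda(E,c)\ne\emptyset$. Let $\beta$ be given by Lemma~\ref{le:stolz}. For $0<\eta<1$, the function $\gamma=(1-\eta)\beta$ satisfies the hypothesis of Lemma~\ref{le:onef} with $L=8K^2$. Moreover, $|1-\gamma|\le\eta+|1-\beta|$, and $\HH(b)\subset\HH(\gamma)$ contractively. So there is $C_1=C_1(K,c)$ such that, for each $\eta$ and each $f$ in the unit ball of $\HH(b)$, some $\tau\in\TT=\TT(E,c)$ satisfies
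\begin{equation}\label{eq:ell}
\ell_{f,\eta}(\tau):=\int\frac{\tau|f|^2}{\eta+|1-\beta|}\le C_1.
\end{equation}

We make $\tau$ independent of $f$ and $\eta$ by a minimax argument, of the kind used in the Maurey--Nikishin factorization theorems. The set $\TT$ is convex, and closed in $L^2$ by Fatou's lemma. Being bounded in $L^\infty$, it is weak* compact, and the functionals $\ell_{f,\eta}$ are continuous on it. It suffices then to satisfy finitely many of the inequalities \eqref{eq:ell}. By monotonicity we may assume that they involve the same $\eta$, and functions $f_1,\dots,f_k$.

If this were impossible, we could separate the compact convex set of vectors $(\ell_{f_i,\eta}(\tau))_{i=1}^k$, $\tau\in\TT$, from $(-\infty,C_1]^k$. This would give $t_i\ge0$, with $\sum t_i=1$, such that $\sum t_i\ell_{f_i,\eta}>C_1$ on $\TT$. But Lemma~\ref{le:model}(3) shows that $\sum t_i|f_i|^2=|f|^2$ on $\bbT$ for some $f$ in the unit ball of $\HH(b)$, and we have contradicted \eqref{eq:ell}.

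Letting $\eta\to0$, we obtain $\tau\in\TT$ with $\int\tau|f|^2/|1-\beta|\le C_1\|f\|_b^2$ for all $f\in\HH(b)$. Let $\Phi$ be outer with $|\Phi|^2=\tau/|1-\beta|$. Then $\|a\Phi\|_\II^2\le C_1$, so $a\Phi\in H^\infty$ by Lemma~\ref{le:I}(1). As $1-\beta$ is outer, Lemma~\ref{le:stolz} gives, for $z\in\Lambda(E,c)$,
\[
|a(z)\Phi(z)|^2\ge\frac{e^{-C_0}|a(z)|^2}{|1-\beta(z)|}\ge\frac{c^3e^{-C_0}}{8K^2}\,G_b(z).
\]
We take $\psi_0$ to be a constant multiple of $a\Phi$.
\end{proof}

\section{The main result}

\begin{theorem}\label{th:main}
Let $b:\bbD\to\bbD$ be analytic, and let $\varphi_1,\dots,\varphi_n\in\MM_b$ have companions $\psi_1,\dots,\psi_n$. The following are equivalent:
\begin{enumerate}
\item There are $\theta_1,\dots,\theta_n\in\MM_b$ with $\sum\varphi_j\theta_j=1$.
\item $\sum\varphi_j\HH(b)=\HH(b)$.
\item Conditions {\rm(C1)} and {\rm(C2)} are satisfied.
\end{enumerate}
If $\|\varphi_j\|_\MM\le1$, $\|\varphi_j-\bar\psi_j\|_\II\le2$, and both infima in {\rm(3)} are at least $\delta$, where $0<\delta<1$, then one can choose $\|\theta_j\|_\MM\le C(n,\delta)$. The constant does not depend on $b$.
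\end{theorem}

\begin{proof}
(1)$\implies$(2) is obvious, and (2)$\implies$(3) is Lemma~\ref{le:necessary}. Assume (3). After multiplying all the functions by a small positive constant, we may suppose that they are normalized as in the last assertion. All the bounds below depend only on $n$ and $\delta$.

Let $g=\sum|\varphi_j-\bar\psi_j|$, so that $\|g\|_\infty\le\|g\|_\II\le2n$. The set $E=\{g>\delta/4\}$ satisfies $\|1_E\|_\II\le8n/\delta$. Suppose $z\in\bbD$ and $\sum|\psi_j(z)|<\delta/2$. Then $G_b(z)^{1/2}>\delta/2$ by (C2), while by (C1)
\begin{equation}\label{eq:Pg}
\frac\delta2<\sum|\varphi_j(z)-\overline{\psi_j(z)}|\le P[g](z)\le\frac\delta4+2n\,\omega(z,E).
\end{equation}
So $z\in\Lambda(E,\delta/(8n))$. If $b$ is nonextreme, let $\psi_0$ be given by Proposition~\ref{pr:zero}, with $K=8n/\delta$ and $c=\delta/(8n)$. If $b$ is extreme there is no such $z$, and we take $\psi_0=0$. In both cases $\psi_0$ is a companion of $\varphi_0:=0$, and
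\[
\sum_{j=0}^n|\psi_j|\ge\delta/2\quad\text{in }\bbD.
\]

The $\psi_j$ are multipliers, with norms controlled by Lemma~\ref{le:I}(1) and Proposition~\ref{pr:companion}(1). So the products $p_{ij}=\varphi_i\psi_j$, $0\le i,j\le n$, belong to the ideal of $\MM_b$ generated by $\varphi_1,\dots,\varphi_n$. Moreover,
\[
p_{ij}-\overline{p_{ji}}=(\varphi_i-\bar\psi_i)\psi_j+\bar\psi_i(\psi_j-\bar\varphi_j)\in\II_b.
\]
Therefore the functions $p_{ij}+p_{ji}$ and $\sqrt{-1}\,(p_{ij}-p_{ji})$ belong to this ideal and have imaginary parts in $\II_b$. The sum of the squares of their moduli is
\[
4\sum_i|\varphi_i|^2\sum_j|\psi_j|^2,
\]
which is bounded above and below in $\bbD$. Theorem~\ref{th:real} expresses $1$ as a combination of these functions, with coefficients in $H^\infty$ whose imaginary parts are in $\II_b$. By Proposition~\ref{pr:companion}(1) the coefficients are multipliers, with controlled norms. This proves (1) and the last assertion.
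\end{proof}

For the functions $b$ of Example~\ref{ex:denjoy}, Theorem~\ref{th:main} is the corona theorem for Denjoy domains. In general, it identifies the maximal ideals. Regard $\bbD$ as a subset of the maximal ideal space $M(H^\infty)$, and let $Z_b$ be the intersection, over $\epsilon>0$, of the closures of the sets $\{z\in\bbD:G_b(z)<\epsilon\}$.

\begin{corollary}\label{co:characters}
The characters of $\MM_b$ are precisely the maps
\[
\varphi\mapsto\xi(\varphi)\quad(\xi\in M(H^\infty))\qquad\text{and}\qquad\varphi\mapsto\overline{\xi(\psi)}\quad(\xi\in Z_b),
\]
where $\psi$ is any companion of $\varphi$. The spectrum of multiplication by $\varphi$ on $\HH(b)$ is the union of the closure of $\varphi(\bbD)$ and the set of all limits of sequences $\overline{\psi(z_k)}$ with $G_b(z_k)\to0$.
\end{corollary}

\begin{proof}
By Lemma~\ref{le:I}(2), two companions of $\varphi$ coincide on $Z_b$. So the listed maps are well defined characters, and they form a compact set. The kernel of any other character would contain finitely many multipliers with no common zero on this set. These would satisfy (C1) and (C2), contradicting Theorem~\ref{th:main}. For the second assertion, apply the theorem to $\varphi-\lambda$, which has companion $\psi-\bar\lambda$.
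\end{proof}

\section{Density of the disc}

It remains to decide for which $b$ condition (C2) is superfluous. The obstruction is the one in Lemma~\ref{le:bad}, and the next lemma detects it in terms of the two means. We note first that, if $A_b(z)\ge\epsilon$, then the set $E_z=\{\rho_z\ge\epsilon/2\}$ satisfies
\begin{equation}\label{eq:Ez}
\omega(z,E_z)\ge\frac\epsilon2,\qquad\Delta^2\ge\frac\epsilon8(1-|b(z)|^2)\ge c_b\,\epsilon(1-|z|)\ \text{ on }E_z,
\end{equation}
with $c_b>0$ depending only on $b$. This follows from $\rho_z\le1$, \eqref{eq:rho} and the Schwarz lemma.

\begin{lemma}\label{le:glue}
Suppose $b$ is nonextreme, $G_b(z_n)\to0$ and $A_b(z_n)\ge\epsilon>0$. Then there are a set $E$ with $1_E\in\II_b$ and points $w_n$ such that $\inf_n\omega(w_n,E)>0$ and $G_b(w_n)\to0$.
\end{lemma}

\begin{proof}
Since $G_b$ is positive and continuous, we may assume that $z_n\to\zeta_0\in\bbT$. The positive constants below do not depend on $n$. Choose integers $N_n\to\infty$ so slowly that $N_n^{-1}\log G_b(z_n)\to-\infty$.

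By \eqref{eq:Ez}, there is an arc centered at $z_n/|z_n|$, of length comparable to $1-|z_n|$, in which $E_{z_n}$ has density at least $c_1$. Divide it into $N_n$ equal arcs, and select one of them, $I_n$, with $m(E_{z_n}\cap I_n)\ge c_1m(I_n)$. Let $E_n$ be obtained from $E_{z_n}\cap I_n$ by removing the arc of measure $c_1m(I_n)/2$ centered at $\zeta_0$. Let $w_n$ be the point on the radius through the center of $I_n$ with $1-|w_n|=m(I_n)$. Then $\omega(w_n,E_n)\ge c_2$, and the Poisson kernel of $w_n$ is at least $c_3/N_n$ times that of $z_n$. Since $\log\rho_{z_n}\le0$, formula \eqref{eq:rho} gives
\[
\log\big(G_b(w_n)(1-|b_{z_n}(w_n)|^2)\big)=P[\log\rho_{z_n}](w_n)\le\frac{c_3}{N_n}\log G_b(z_n)\to-\infty.
\]
On the other hand, $1-|b_{z_n}(w_n)|^2\ge P[\rho_{z_n}](w_n)\ge c_2\epsilon/2$. Hence $G_b(w_n)\to0$.

Define $J_n:\HH(b)\to L^2$ by $J_nf=1_{E_n}f/\Delta$. By Lemma~\ref{le:I}(3), $\|J_n\|^2\le2/\epsilon$. By \eqref{eq:Ez}, $\int_{E_n}\Delta^{-2}\le c_4/N_n$. As polynomials are dense, $J_n\to0$ strongly. From \eqref{eq:Y} we obtain
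\[
J_n(Y^*-\bar\zeta_0)f=(\bar\zeta-\bar\zeta_0)J_nf-f(0)\bar\zeta J_n1+\langle f,b\rangle_bJ_nS^*b.
\]
The sets $E_n$ shrink to $\zeta_0$, so $\|J_n(Y^*-\bar\zeta_0)\|\to0$. For fixed $k$ we have $J_k=R_kJ_k(Y-\zeta_0)$, where $R_k$ is multiplication by the bounded function $1_{E_k}/(\zeta-\zeta_0)$. Therefore
\[
\|J_nJ_k^*\|=\|J_n(Y^*-\bar\zeta_0)J_k^*R_k^*\|\to0\qquad(n\to\infty).
\]
Passing to a subsequence, we may suppose that $\|J_nJ_k^*\|\le2^{-n}$ for $k<n$. The operator matrix $(J_nJ_k^*)$ is then bounded, which means that $\sum\|J_nf\|_2^2\le C\|f\|_b^2$. So $E=\bigcup E_n$ has the required properties.
\end{proof}

\begin{theorem}\label{th:dense}
For an analytic function $b:\bbD\to\bbD$ the following are equivalent:
\begin{enumerate}
\item The evaluations at points of $\bbD$ are dense in the maximal ideal space of $\MM_b$.
\item For all $n$ and $\delta>0$ there is a constant $C$ such that, whenever $\|\varphi_j\|_\MM\le1$ and $\sum_{j=1}^n|\varphi_j|\ge\delta$ in $\bbD$, equation \eqref{eq:bezout} has a solution with $\|\theta_j\|_\MM\le C$.
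\item $A_b(z_k)\to0$ for every sequence $(z_k)$ in $\bbD$ with $G_b(z_k)\to0$.
\end{enumerate}
\end{theorem}

\begin{proof}
(3)$\implies$(2). Choose companions as in Proposition~\ref{pr:companion}(2), and let $g=\sum|\varphi_j-\bar\psi_j|$. If $\sum|\psi_j(z)|<\delta/2$, then as in \eqref{eq:Pg}, and by Lemma~\ref{le:I}(1),
\[
\delta/2<P[g](z)\le2nA_b(z)^{1/2}.
\]
By (3), $G_b(z)$ is then bounded below in terms of $n$, $\delta$ and $b$. So (C2) holds with a uniform bound, and Theorem~\ref{th:main} applies.

(2)$\implies$(1) is standard Gelfand theory.

(1)$\implies$(3). Suppose (3) fails. Then there is a noninvertible multiplier that is bounded away from $0$ in $\bbD$. If $b$ is extreme, it is not inner, and this is Example~\ref{ex:bad}. If $b$ is nonextreme, it follows from Lemmas~\ref{le:glue} and~\ref{le:bad}. A character that annihilates this multiplier is not in the closure of $\bbD$.
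\end{proof}

Condition (3) is the one given in the introduction, $\beta$ being the composition of $b_z$ with an automorphism of $\bbD$ that sends $0$ to $z$. It is easy to check for large classes of functions, with no assumption on their inner factors.

\begin{corollary}
The conditions of Theorem~\ref{th:dense} are satisfied in each of the following cases:
\begin{enumerate}
\item $\log(1-|b|^2)\in BMO$;
\item $b$ is nonextreme and $\Delta$ is Lipschitz on $\bbT$.
\end{enumerate}
\end{corollary}

\begin{proof}
Suppose $A_b(z)\ge\epsilon$. By \eqref{eq:Ez}, it is enough to find $\zeta_0\in E_z$ at which \eqref{eq:Ez} holds and $\Delta(\zeta_0)\le C|a(z)|$. Here and below, constants depend only on $b$ and $\epsilon$.

(1) The $BMO$ condition says that $P\big[\,\big|\log\Delta-\log|a(z)|\,\big|\,\big](z)$ is bounded independently of $z$. Since $\omega(z,E_z)\ge\epsilon/2$, Chebyshev's inequality provides $\zeta_0$.

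(2) Choose $\zeta_0\in E_z$ with $|\zeta_0-z|\le C(1-|z|)$, and let $d=\Delta(\zeta_0)$. By \eqref{eq:Ez}, $1-|z|\le Cd^2$. We have $\Delta\ge d/2$ on an arc $I$ centered at $\zeta_0$, of length comparable to $d$. Outside $I$ the Poisson kernel of $z$ is at most $C(1-|z|)/d^2$, and so it is bounded. Therefore
\[
\log\frac d{|a(z)|}=P\Big[\log\frac d\Delta\Big](z)\le\log2+C\|\log\Delta\|_1.\qedhere
\]
\end{proof}

The first case includes the rational functions that are not inner, as well as $b=(1+u)/2$ for any nonconstant inner function $u$. The second includes all nonextreme $b$ with $|b|^2\in C^2(\bbT)$, since the square root of a nonnegative $C^2$ function is Lipschitz.

Our arguments rely on the commutativity of the algebra of companions. For a row-valued function $B$, the exterior part of the Sz.-Nagy--Foias model consists of vector-valued functions, and one expects the companions to be matrices. We are thus led to the following problem.
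\smallskip

{\bf Question:} If $B$ is a contractive row with finitely many entries, and multipliers $\varphi_j$ of $\HH(B)$ satisfy $\sum\varphi_j\HH(B)=\HH(B)$, do they generate the multiplier algebra?

\end{document}
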